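\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Adiabatic invariance of self-gravitating spherical galaxies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the spherically symmetric gravitational Vlasov-Poisson system in an external field that changes by a finite amount in a time of order $1/\eps$. In stellar dynamics the response is computed by assuming that the distribution function remains the same function of the actions. We prove this principle, with the self-gravity of the stars fully included. First, we show that a compactly supported function of the actions, nonincreasing in the radial action, determines exactly one equilibrium in each external field. Second, we show that the solution follows these equilibria on the whole slow time scale, with the optimal error $O(\eps)$. The results cover King models and polytropes. The change of the field may be arbitrarily large, and no Landau damping is assumed. The proof resembles the approach of Lin and Xu to metastability: the perturbation is measured by the Hamiltonian of the linearized equation, and the work of the slow force is removed by a time average.
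\end{abstract}

\section{Introduction}

Consider the gravitational Vlasov-Poisson (VP) system in a slowly varying external potential,
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf-\nabla_x\big(V(\eps t,x)+U_f\big)\cdot\nabla_vf=0,
\qquad U_f=-\frac1{|x|}*\rho_f,
\end{equation}
where $x,v\in\mathbb R^3$, $\rho_f=\int f\,dv$ and $0<\eps\ll1$. We call $\tau=\eps t$ the slow time and denote $\partial_\tau$ by a dot. All functions are spherically symmetric. Thus $f$ depends on $r=|x|$, $w=x\cdot v/r$ and $L=|x\times v|$, and $dx\,dv=8\pi^2L\,dL\,dr\,dw$. In a radial potential $W$ vanishing at infinity, a star of energy $E=\frac12|v|^2+W<0$ has the radial action
\[
J_W(E,L)=\frac1\pi\int_0^\infty\Big(2E-2W(r)-\frac{L^2}{r^2}\Big)_+^{1/2}dr .
\]
Its orbit encloses the area $2\pi J_W$ in the $(r,w)$ half plane.

The slow growth of a central mass, the infall of gas and the loss of gas all lead to (\ref{VP}). Since the work of Peebles \cite{peebles} and Young \cite{young}, such problems have been solved by the following rule, see \cite{BT}. One writes the initial equilibrium as a function $\cF(J,L)$ of the actions, keeps $\cF$ fixed, and solves for the self-consistent potential at each $\tau$. This rule underlies the theory of adiabatic contraction of dark halos (\cite{BFFP} \cite{SM}) and of density spikes around black holes (\cite{GS}). To our knowledge it has not been proved for a self-gravitating system. The classical adiabatic theorem applies to a star in a \emph{given} slow potential, whereas $U_f$ may oscillate on the orbital time scale and resonate with the orbits. One cannot expect such oscillations to die out. Undamped linear modes are studied in \cite{HRS} and are proved to exist for some shells in \cite{HRSS}. They are also seen numerically for King models \cite{straub}.

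We make the following assumptions on the function $\cF:[0,\infty)^2\to[0,\infty)$.

\smallskip
(F1) $\cF\not\equiv0$ is continuous and compactly supported. It is nonincreasing and Lipschitz in $J$, uniformly in $L$.

(F2) $\partial_J\cF$ exists and is continuous off a closed set which meets every line $L=\mathrm{const}$ in a set of measure zero.
\smallskip

\noindent For $0\le\tau\le\tau_1$, with $\tau_1$ arbitrary, the external potential is
\[
V(\tau,\cdot)=-\frac1{|x|}*\sigma(\tau,\cdot)-\frac{M_\bullet(\tau)}{|x|}.
\]
Here $\sigma\ge0$ is radial and $C^2$ in $(\tau,x)$, and its derivatives of order at most two are $O((1+r)^{-4})$. We treat two cases.

\smallskip
(A) (Smooth external mass) $M_\bullet\equiv0$. Moreover, either $\cF(0,0)>0$, or $\sigma(\tau,0)>0$ for all $\tau$.

(B) (Central point mass) $M_\bullet\in C^2$ is positive, and $\cF=0$ for $L\le L_0$, with some $L_0>0$.
\smallskip

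\noindent The King models $(e^{E_0-E}-1)_+$ and the polytropes $(E_0-E)_+^k$, $1\le k<7/2$, satisfy (F1), (F2) and $\cF(0,0)>0$ when written in terms of their own actions. This follows from (\ref{period}) and (\ref{varJ}) below. Denote
\[
f_W=\cF\big(J_W(E,L),L\big)\ \text{ where }E<0,\qquad f_W=0\ \text{ where }E\ge0 .
\]
Our first result says that the rule above has a unique outcome.

\begin{theorem}\label{thm-eq}
Assume (F1), (F2), and (A) or (B). For each $\tau\in[0,\tau_1]$ there is exactly one continuous, compactly supported $\bar f_\tau\not\equiv0$ such that
\[
\bar f_\tau=f_{W_\tau},\qquad W_\tau=V(\tau,\cdot)+U_{\bar f_\tau}.
\]
Its density is a $C^1$ function of $\tau$ in the uniform norm.
\end{theorem}

In particular $\bar f_\tau$ depends on the present external field and not on its history. Equilibria with prescribed $\cF$ are routinely computed by iteration (\cite{young} \cite{posti}). We know of no earlier proof that they exist and are unique.

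By a solution of (\ref{VP}) we mean a bounded $f\ge0$ which is constant along its characteristics and has bounded support on bounded time intervals. We refer to \cite{batt} \cite{rein} for global existence in spherical symmetry, and to \cite{schulze} for a central point mass. Our estimate holds for any solution. We call a bounded, compactly supported $f$ \emph{accessible} if, for almost every $L$, the functions $f(\cdot,\cdot,L)$ and $\bar f_0(\cdot,\cdot,L)$ are equimeasurable with respect to $dr\,dw$. This property is preserved by (\ref{VP}), and every $\bar f_\tau$ has it. For accessible $f$, put
\begin{equation}\label{defK}
\cK_\tau(f)=\int\bar E_\tau\,(f-\bar f_\tau)\,dx\,dv\ \ge0,\qquad \bar E_\tau=\tfrac12|v|^2+W_\tau .
\end{equation}
For the time dependent problem we prove the following.

\begin{theorem}\label{thm-main}
Assume (F1), (F2), and (A) or (B). There exist $\eps_0,d,C>0$ such that the following holds for $0<\eps\le\eps_0$.

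i) If $f$ solves (\ref{VP}) and $f(0)$ is accessible with $\cK_0(f(0))\le d$, then
\begin{equation}\label{main}
\|f(t)-\bar f_{\eps t}\|_{L^1\cap L^2}+\|\nabla U_{f(t)}-\nabla U_{\bar f_{\eps t}}\|_{L^2}\le C\big(\eps+\cK_0(f(0))^{1/2}\big)
\end{equation}
for $0\le t\le\tau_1/\eps$. If $V$ is frozen after $\tau_1$, then (\ref{main}) holds for all $t\ge0$.

ii) Let $f(0)=\bar f_0$, and let $\cF$ be strictly decreasing in $J$ where it is positive. Let $J(t)$ be the action of a star in the potential $W_{\eps t}$. For each $\eta>0$, the mass of the stars with $|J(t)-J(0)|>\eta$ tends to zero as $\eps\to0$, uniformly for $0\le t\le\tau_1/\eps$.
\end{theorem}

For $f(0)=\bar f_0$ the error is $O(\eps)$, and this rate cannot be improved (Remark \ref{rmk-sharp}). There is no restriction on the size of $V(\tau_1)-V(0)$, or on the mass of the galaxy relative to the external mass.

We now explain the proof. It shares its Hamiltonian viewpoint with the method of Lin and Xu \cite{LX} for the Navier-Stokes equation near the slowly decaying Kolmogorov flow. They write the fast linearized dynamics as $\partial_tg=\cJ\cL g$, with $\cJ$ anti-selfadjoint and $\cL$ positive on a suitable subspace. The form $\langle\cL g,g\rangle$ is then changed only by the slow terms. Moreover $e^{t\cJ\cL}$ is unitary for this form, so the RAGE theorem controls the time average of compact observables, as in \cite{CKRZ} for passive scalars.

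The VP system has the same structure. Write $\bar f=F(\bar E,L)$, let $\cT$ be the derivative along the orbits of $W$, and let $\Pi$ be the average over these orbits. The linearized equation at $\bar f$ is
\begin{equation}\label{JL}
\partial_tg=\cJ\cL g,\qquad \cJ=-|F_E|\,\cT,\qquad \cL g=\frac g{|F_E|}+U_g,
\end{equation}
and $\cL$ is positive on $\{\Pi g=0\}$ by Antonov's theorem. The nonlinear counterpart of $\frac12\langle\cL g,g\rangle$ is the energy excess $\cD$ of $f=\bar f+g$ over $\bar f$. In place of the dissipation law of \cite{LX}, it satisfies
\begin{equation}\label{law0}
\frac{d\cD}{dt}=\eps\int\dot V\,g\,dx\,dv .
\end{equation}
The right side is linear in $g$. Estimating it directly gives only $\cD^{1/2}\le C\eps t$, which says nothing when $t\sim1/\eps$. However, for $\Pi g=0$ it equals $-\eps\langle\cL\dot{\bar f},g\rangle$, a rank one observable, and $\dot{\bar f}=\cJ\xi$ for an explicit function $\xi$. Hence along (\ref{JL})
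\[
\int\dot Vg=-\langle\cJ\xi,\cL g\rangle=\frac d{dt}\langle\xi,g\rangle ,
\]
and the time average of the work vanishes. This identity takes the place of the RAGE theorem. We need the average of the observable and not of its square, so nonzero eigenvalues do no harm.

Two difficulties remain. First, the errors in this identity for the nonlinear equation must be $O(\cD)$, because a bound $o(\cD^{1/2})$ would not close. We obtain this from a rearrangement inequality and from estimates on $\xi$ which are uniform up to circular and radial orbits. Second, the equilibria must be continued over an arbitrarily large range of external fields. Here the positivity of $\cL$ excludes bifurcations, and a weighted virial identity keeps the galaxy bounded.

The closest rigorous results are the nonlinear stability theorems of Guo and Rein \cite{GR}, Guo and Lin \cite{GL}, and Lemou, M\'ehats and Rapha\"el \cite{LMR1} \cite{LMR2}. They concern a fixed equilibrium of the autonomous system, so they do not describe a finite change of the galaxy. Recent work on damping (\cite{HRSS} \cite{weder}) treats the linearized equation at a fixed equilibrium, and \cite{HRSS} also uses the RAGE theorem. We borrow the proof of Antonov's inequality from \cite{KS} \cite{GR}, the duality argument from \cite{GL}, and the use of rearrangements at fixed $L$ from \cite{LMR1}. Removing a slow forcing by an integration by parts in time is the device of the linear adiabatic theorem \cite{kato}. For 2D Euler flows in slowly deforming domains, an analogous evolution was derived formally in \cite{VW}.

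Section \ref{sec-eq} constructs the equilibria and the function $\xi$. Section \ref{sec-dyn} contains the nonlinear estimate, first for a smooth external mass and then for a point mass. The estimates on single orbits are proved in the Appendix.

\section{Equilibria with prescribed actions}\label{sec-eq}

We assume (A) until Section \ref{sec-point}. Constants $c,C>0$ depend only on $\cF$ and $V$, and $\|\cdot\|$ is the $L^2$ norm. Integrals with no measure indicated are taken in $dx\,dv$.

\subsection{Orbits and a priori bounds}

Let $W$ be a radial $C^2$ potential vanishing at infinity. Put $s=r^2/2$ and $Y(s)=r^2W(r)$. Primes on $Y$ and $P$ denote derivatives in $s$, and other primes denote derivatives in $r$. Along an orbit with $E<0$,
\begin{equation}\label{orbit}
\Big(\frac{ds}{dt}\Big)^2=r^2w^2=P(s):=4Es-2Y(s)-L^2,\qquad \frac{d^2s}{dt^2}=2E-Y'(s).
\end{equation}
Since $Y''=\Delta W+W'/r$, the function $P$ is concave if $\Delta W\ge0$. Let $s_-\le s_+$ be its zeros, and let $r_\pm$ be the corresponding radii. If $Y''>0$, the formula for second divided differences gives
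\begin{equation}\label{defN}
P(s)=(s-s_-)(s_+-s)N,\qquad N=2\int_\Sigma Y''(a_1s_-+a_2s+a_3s_+)\,da_1da_2,
\end{equation}
where $\Sigma=\{a_i\ge0,\ a_1+a_2+a_3=1\}$. Thus $N$ is an average of $Y''$. We parametrize the orbit by
\begin{equation}\label{theta}
s=s_-\cos^2\tfrac\theta2+s_+\sin^2\tfrac\theta2,\qquad dt=N^{-1/2}d\theta .
\end{equation}
The radial period and the orbit average of a radial function $\phi$ are
\begin{equation}\label{period}
T=\int_0^{2\pi}N^{-1/2}d\theta,\qquad \Pi\phi=\frac1T\int_0^{2\pi}\phi\,N^{-1/2}d\theta .
\end{equation}
These formulas are continuous in $(x,v)$ and in $W\in C^2$, including at circular and radial orbits. We also define
\begin{equation}\label{Xi}
\Xi[\phi]=\int_0^\theta(\phi-\Pi\phi)N^{-1/2}d\theta',\qquad\text{so that}\quad\cT\,\Xi[\phi]=\phi-\Pi\phi .
\end{equation}
This function is odd in $w$ and vanishes at both turning points. If $E$ and $W$ are varied by $\delta E$ and $\delta W$ at fixed $L$, then
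\begin{equation}\label{varJ}
\delta J=\frac T{2\pi}\,(\delta E-\Pi\,\delta W).
\end{equation}

For the continuation argument we insert a factor $\mu\in[0,1]$. An \emph{equilibrium for $(\mu,\sigma)$} is a continuous, compactly supported $f$ such that $f=\mu f_W$, where $W=V+U_f\not\equiv0$ and $\Delta V=4\pi\sigma$. Since $W\le-c/r$ at infinity, $J_W\to\infty$ as $E\uparrow0$. So $f$ has mass $\mu M$, with $M=16\pi^3\iint\cF\,L\,dL\,dJ$. We write
\[
F(E,L)=\mu\,\cF(J_W(E,L),L)\quad(E<0),\qquad F(E,L)=0\quad(E\ge0).
\]
Below the energy of the circular orbit, $F$ is constant in $E$.

Consider a compact $C^1$ path of parameters $(\mu,\sigma)$ along which $\sigma\ge0$ obeys the bounds stated in the Introduction. We call it \emph{admissible} if either $\sigma(0)>0$ along the path, or $\mu=1$ along the path and $\cF(0,0)>0$.

\begin{lemma}\label{lem-apriori}
There are $R,e_0,c,C>0$ such that every equilibrium on an admissible path satisfies
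\[
\rho_f\le C,\qquad W'/r\ge c(1+r)^{-3},\qquad f=0\ \text{ where }r>R\text{ or }E>-3e_0 .
\]
The set of these equilibria is compact in the uniform norm.
\end{lemma}

\begin{proof}
\emph{Step 1.} We claim that $r|v|\le C(J+L)$ whenever $Y''\ge0$. We have $r^2|v|^2=L^2+P$. If $s_-\le s_+/2$, the concavity of $\sqrt P$ gives
\[
J=\frac1\pi\int_{s_-}^{s_+}\frac{\sqrt P}{2s}\,ds\ge\frac{\max\sqrt P}{8\pi}.
\]
If $s_->s_+/2$, we use $P(0)=-L^2$ and $P(s_-)=0$ to get $P\le L^2(s_+-s_-)/s_-\le L^2$ on the orbit. This proves the claim. Hence $r|v|\le K$ on $\{f_W>0\}$, with $K$ depending only on $\cF$.

\emph{Step 2.} There are $r_1,m_1>0$ such that $r^2W'\ge2m_1$ for $r\ge r_1$. This is clear if $\sigma(0)>0$. Otherwise $\mu=1$. Let $m(r)\le r^2W'$ be the mass of $f$ inside radius $r$. We integrate
\[
\cT(r^3w)=3r^2w^2+L^2-r^3W'
\]
against $f$ and obtain $\int_0^\infty r\,m\,dm\le3K^2M$. The left side is at least $\frac38M^2$ times the half mass radius. So we may take $r_1=8K^2/M$ and $m_1=M/4$.

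\emph{Step 3.} Suppose only that $Y''\ge0$, and that $r^2W'\ge m_1$ for $r\ge r_1$. Take an orbit in $\{f_W>0\}$ with $r_+\ge2r_1$. If it reaches $r=r_+/2$, then at this point $\frac12|v|^2\ge W(r_+)-W(r_+/2)\ge m_1/r_+$. If it does not, then $L^2\ge r_-^3W'(r_-)\ge m_1r_+/2$. In both cases $K^2\ge m_1r_+/2$. Therefore
\[
r_+\le R:=\max(2r_1,2K^2/m_1).
\]
For an equilibrium, $L^2/r_+^2\le r_+W'(r_+)\le|W(r_+)|$. Thus $E\le\frac12W(r_+)\le-m_1/(2R)=:-3e_0$.

\emph{Step 4.} Since $f$ is bounded and supported in $|v|^2\le2|W(0)|$,
\[
\|\rho_f\|_\infty\le C|W(0)|^{3/2}\le C\big(1+\|\rho_f\|_\infty^{1/3}\big)^{3/2}.
\]
So $\rho_f\le C$. The lower bound on $W'/r$ follows once $\Delta W\ge c$ on a fixed ball around the origin. This is clear if $\sigma(0)>0$. Otherwise let $|x|,|v|\le\delta$ with $\delta$ small. Then $E-W(0)\le C\delta^2$, and the orbit stays in $r\le2r_1$ by Step 2. Hence $J\le C\delta$, $L\le\delta^2$, and $f\ge\frac12\cF(0,0)$ at such points.

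Finally, any sequence of equilibria has a subsequence along which the potentials converge uniformly. The action is continuous in $(E,L,W)$ for $E<0$ under this convergence. So the equilibria converge uniformly to an equilibrium.
\end{proof}

\subsection{The linearized operator}

For an equilibrium and radial $h,k\in\dot H^1(\mathbb R^3)$, define
\[
Q(h,k)=\int|F_E|\,(h-\Pi h)(k-\Pi k).
\]
This form is bounded, since $F_E$ is bounded and has bounded support in phase space. The next lemma is the dual form of the positivity of $\cL$ on $\{\Pi g=0\}$. It is Antonov's inequality, here with an external field and a uniform constant.

\begin{lemma}\label{lem-antonov}
There is $\kappa<1$ such that $Q(h,h)\le\frac\kappa{4\pi}\|\nabla h\|^2$ for every equilibrium on an admissible path and every radial $h\in\dot H^1$.
\end{lemma}

\begin{proof}
By density we may take $h$ smooth. Let $\zeta=\Xi[h]$. By (\ref{orbit}), $y=ds/dt$ solves $\cT^2y+Y''y=0$. It is positive between the turning points and has simple zeros there. Since $\zeta$ vanishes at the turning points, on each half orbit
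\[
\int\big((\cT\zeta)^2-Y''\zeta^2\big)\,dt=\int y^2\big(\cT(\zeta/y)\big)^2dt\ge0 .
\]
By Lemma \ref{lem-apriori}, $4\pi\rho_f\le\kappa Y''$ for some $\kappa<1$. Hence
\[
\int|F_E|\,4\pi\rho_f\,\zeta^2\le\kappa\,Q(h,h).
\]
An integration by parts in $w$ gives $\int|F_E|w^2dv=\rho_f$. By the Cauchy-Schwarz inequality,
\[
Q(h,h)=\int|F_E|\,h\,\cT\zeta=-\int|F_E|\,\zeta\,w\,h'\le\big(\kappa\,Q(h,h)\big)^{1/2}\Big(\frac1{4\pi}\|\nabla h\|^2\Big)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Continuation of the equilibria}

Let $X$ be the space of continuous radial functions on $\mathbb R^3$ which vanish for $r\ge R+1$, with the uniform norm. For $\varrho\in X$ let $h_\varrho=-|x|^{-1}*\varrho$. Since $\varrho$ is radial, this is a bounded map from $X$ into $C^2$.

\begin{lemma}\label{lem-C1}
Near an equilibrium, the map $\varrho\mapsto\mu\int f_W\,dv$, with $W=V+h_\varrho$, takes values in $X$. It is $C^1$ jointly in $\varrho$ and the parameter of the path. Its derivative with respect to $W$ is
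\begin{equation}\label{deriv}
h\mapsto\int F_E\,(h-\Pi h)\,dv .
\end{equation}
\end{lemma}

\begin{proof}
The nearby potentials satisfy $Y''>0$, and $r^2W'\ge m_1$ for $r\ge r_1$. By Step 3 above, the functions $f_W$ are supported in a fixed bounded set contained in $\{r\le R\}$.

Fix $r$ and $W$. By (\ref{varJ}) we have $\partial_wJ=wT/2\pi$. So by (F2), for almost every $v$ the point $(J,L)$ lies outside the exceptional set. For $r=0$ the same holds, because then $L=0$ and $J$ is a function of $|v|$ with positive derivative. Formula (\ref{deriv}) for the directional derivative now follows from (\ref{varJ}) and the Lipschitz bound in (F1).

Let $(r_n,W_n)\to(r,W)$. Then $F_E=\mu\,\partial_J\cF\,T/2\pi$ converges boundedly for almost every $v$. By (\ref{period}), $h-\Pi h$ converges uniformly for $\|h\|_{C^1}\le1$. By dominated convergence, (\ref{deriv}) is continuous in $W$ as an operator from $C^1$ to $X$.
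\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-eq} in case (A)]
Equilibria correspond to fixed points of the map in Lemma \ref{lem-C1}. Its derivative in $\varrho$ is compact, because (\ref{deriv}) is bounded from $C^0$ to $X$ and $\varrho\mapsto h_\varrho$ is compact into $C^0$ on balls. If $\varrho$ is fixed by this derivative, then
\[
\frac1{4\pi}\|\nabla h_\varrho\|^2=-\int h_\varrho\,\varrho\,dx=Q(h_\varrho,h_\varrho),
\]
and $\varrho=0$ by Lemma \ref{lem-antonov}. So the implicit function theorem applies at every equilibrium. Together with the compactness in Lemma \ref{lem-apriori}, this shows that the number of equilibria is finite and constant along an admissible path.

Fix a smooth, compactly supported radial $\sigma_0\ge0$ with $\sigma_0(0)>0$. For $(0,\sigma+\sigma_0)$ the only equilibrium is $f=0$. The segment from $(0,\sigma+\sigma_0)$ to $(1,\sigma+\sigma_0)$ is admissible, and so is the segment from there to $(1,\sigma)$. Hence there is exactly one equilibrium for $(1,\sigma(\tau))$. The path $\tau\mapsto(1,\sigma(\tau))$ is also admissible, which gives the $C^1$ dependence.
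\end{proof}

From now on $W=W_\tau$, $\bar U=U_{\bar f_\tau}$ and $\bar\rho=\rho_{\bar f_\tau}$, and $F,\cT,\Pi,\Xi,Q$ refer to $\bar f_\tau$. The proof above also gives
\begin{equation}\label{fdot}
\dot{\bar f}=F_E\,(\dot W-\Pi\dot W),\qquad \|\dot W\|_\infty+\|\Delta\dot W\|_\infty\le C .
\end{equation}
Fix a smooth function $0\le\chi(E)\le1$ equal to $1$ for $E\le-2e_0$ and to $0$ for $E\ge-e_0$. We write $\chi$ for $\chi(\bar E)$ and define
\[
\xi_\tau=\chi\,\Xi[\dot W].
\]
Then $\dot{\bar f}=F_E\cT\xi=\cJ\xi$.

\begin{lemma}\label{lem-xi}
The hypotheses of Lemma \ref{lem-orbit} hold on a ball containing all orbits with $\bar E\le-e_0$. The function $\xi_\tau$ is odd in $w$, is supported in a fixed bounded set, and is Lipschitz in $(r,w)$ for each $L>0$. Moreover
\[
\cT\xi=\chi(\dot W-\Pi\dot W),\qquad|\xi|+|\partial_w\xi|\le C,\qquad\|\xi_\tau-\xi_{\tau'}\|\le C|\tau-\tau'| .
\]
\end{lemma}

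\begin{proof}
The set $\{\bar E\le-e_0\}$ is bounded since $|W|\le C/(1+r)$. On its projection, $c\le Y''\le C$ by Lemma \ref{lem-apriori}. Differentiating $\bar\rho=2\pi r^{-2}\iint F\,L\,dL\,dw$ at fixed $(w,L)$, we find
\[
r\bar\rho'=-2\bar\rho+\int F_E\,\Big(rW'-\frac{L^2}{r^2}\Big)dv .
\]
This is bounded, and it is continuous by the proof of Lemma \ref{lem-C1}. Also $r(W'/r)'=\Delta W-3W'/r$. Hence $|sY'''|\le C$. With (\ref{fdot}), Lemma \ref{lem-orbit} applies and gives every assertion except the last.

In the variables $(J,L)$,
\[
Q(h,k)=8\pi^2\iint|\partial_J\cF|\,T\,\big(\Pi(hk)-\Pi h\,\Pi k\big)\,dJ\,L\,dL ,
\]
and $\partial_J\cF$ does not depend on $\tau$. By (\ref{period}) and Lemma \ref{lem-orbit} iii), $|\dot Q(h,k)|\le C\|\nabla h\|\,\|\nabla k\|$. By (\ref{fdot}), for all radial $k\in\dot H^1$,
\[
\frac1{4\pi}\int\nabla\dot{\bar U}\cdot\nabla k\,dx-Q(\dot{\bar U},k)=Q(\dot V,k).
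\]
The left side is uniformly coercive by Lemma \ref{lem-antonov}. Hence $\dot{\bar U}$, and so $\dot W$, is Lipschitz in $\tau$ with values in $\dot H^1$. Finally
\[
\xi_\tau-\xi_{\tau'}=(\chi\Xi)_\tau[\dot W_\tau-\dot W_{\tau'}]+\big((\chi\Xi)_\tau-(\chi\Xi)_{\tau'}\big)[\dot W_{\tau'}].
\]
The periods are bounded, so $\|\chi\Xi[\phi]\|\le C\|\nabla\phi\|$. This bounds the first term. The second is $O(|\tau-\tau'|)$ uniformly, by Lemma \ref{lem-orbit} ii).
\end{proof}

\section{Adiabatic invariance for the nonlinear equation}\label{sec-dyn}

\subsection{The case of a smooth external mass}\label{sec-smooth}

For accessible $f$ denote $g=f-\bar f_\tau$, $h=U_g$ and $\cK=\cK_\tau(f)$. The energy and its excess are
\[
H_\tau(f)=\int\Big(\frac{|v|^2}2+V\Big)f-\frac1{8\pi}\|\nabla U_f\|^2,\qquad
\cD=H_\tau(f)-H_\tau(\bar f_\tau)=\cK-\frac1{8\pi}\|\nabla h\|^2 .
\]
We begin with the law (\ref{law0}).

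\begin{lemma}\label{lem-law}
Along a solution of (\ref{VP}), $\dfrac{d\cD}{dt}=\eps\displaystyle\int\dot Vg$.
\end{lemma}

\begin{proof}
The energy balance for (\ref{VP}) is $\frac d{dt}H_{\eps t}(f)=\eps\int\dot Vf$. On the other hand,
\[
\frac d{d\tau}H_\tau(\bar f_\tau)=\int\dot V\bar f+\int\bar E\,\dot{\bar f}.
\]
The last integral is zero, since $\dot{\bar f}$ has zero average on each orbit by (\ref{fdot}).
\end{proof}

The next lemma collects the consequences of accessibility. Part iii) shows that $\int\Theta(\bar E,L)g$ is in fact of second order in the perturbation.

\begin{lemma}\label{lem-rearr}
Let $f$ be accessible.

i) For every bounded $\psi(x,v)$ with bounded support,
\[
\cK\ge\int\big(\psi g-B(\psi)\big),\qquad B(\psi)=\int_0^\psi\big(F(\bar E-u,L)-F(\bar E,L)\big)\,du .
\]

ii) $\displaystyle\|g\|^2+\int(1-\chi)(1+\bar E_+)|g|\le C\cK$.

iii) If $\Theta(E,L)$ is bounded and Lipschitz in $E$, then
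\[
\Big|\int\Theta(\bar E,L)\,g\Big|\le\|\partial_E\Theta\|_\infty\,\cK .
\]
\end{lemma}

\begin{proof}
For fixed $L$ put
\[
\Gamma(E)=\int_E^\infty F(u,L)\,du,\qquad G(y)=\sup_{E\in\mathbb R}\big(-Ey-\Gamma(E)\big).
\]
For $0\le y\le\cF(0,L)$, which includes the values of $f$, we have $0\le G(y)\le Cy$. The function $b=G(f)+\bar Ef+\Gamma(\bar E)$ is nonnegative, and it vanishes when $f=\bar f$. Since $\int G(f)=\int G(\bar f)$, we get $\int b=\cK$. Taking $E=\bar E-\psi$ in the definition of $G$ gives the pointwise bound
\[
b\ge\psi g-B(\psi).
\]
This proves i). Let $\ell$ be the Lipschitz constant of $F$ in $E$. Then $B(\psi)\le\ell\psi^2/2$, and $\psi=g/\ell$ gives $b\ge g^2/2\ell$. For $\psi=(\bar E+3e_0)_+$ we have $B(\psi)=0$, and so $b\ge(\bar E+3e_0)_+f$. Since $g=f$ and $\bar E\ge-2e_0$ where $\chi\ne1$, part ii) follows.

For iii), let $n(e,L)=\iint_{\{\bar E\ge e\}}g\,dr\,dw$. For almost every $L$ we have $\iint g\,dr\,dw=0$. Also $\bar f$ is nonincreasing in $\bar E$, so among its rearrangements it has the largest integral over $\{\bar E<e\}$. Hence $n\ge0$. By Fubini's theorem,
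\[
\int\Theta g=8\pi^2\iint\partial_E\Theta\;n\,de\,L\,dL,\qquad\cK=8\pi^2\iint n\,de\,L\,dL .\qedhere
\]
\end{proof}

Since $\chi$ has bounded support in phase space, part ii) implies
\begin{equation}\label{L1}
\|g\|_{L^1}\le C(\cK^{1/2}+\cK),\qquad\int|v|^2f\le C(1+\cK).
\end{equation}
We now show that the positivity of $\cL$ persists for the nonlinear functional.

\begin{proposition}\label{prop-coercive}
There are $d_1,c_1>0$ such that, for all $\tau\in[0,\tau_1]$ and all accessible $f$ with $\cK\le d_1$,
\[
c_1\cK\le\cD\le\cK,\qquad\|\nabla h\|^2\le8\pi\cK .
\]
\end{proposition}

\begin{proof}
Here $o(1)$ denotes a quantity which tends to zero with $\cK$, uniformly in $\tau$ and $f$. By (\ref{L1}) and the boundedness of $f$, the density $\rho_g$ is bounded in $L^{5/3}$ and is $o(1)$ in $L^1$. Since $5/3>3/2$, interpolation gives $\|h\|_\infty+\|\nabla h\|=o(1)$.

Let $h^\sharp$ be a radial mollification of $h$ at a scale $\eta$ to be chosen. Then
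\[
\|h-h^\sharp\|\le C\eta\|\nabla h\|,\qquad\|\nabla h^\sharp\|\le\|\nabla h\|,\qquad
\|h^\sharp\|_\infty+\|\Delta h^\sharp\|_\infty\le C_\eta\|\nabla h\| .
\]
We apply Lemma \ref{lem-rearr} i) with $\psi=-\chi(h^\sharp-\Pi h^\sharp)$. Since $-\int hg=\frac1{4\pi}\|\nabla h\|^2$,
\[
\int\psi g=\frac1{4\pi}\|\nabla h\|^2+\int(1-\chi)hg+\int\chi(h-h^\sharp)g+\int\chi\,(\Pi h^\sharp)\,g .
\]
By Lemma \ref{lem-rearr} ii), the first two integrals on the right are bounded by $C\|h\|_\infty\cK$ and $C\eta\|\nabla h\|\cK^{1/2}$. By Lemma \ref{lem-rearr} iii) and Lemma \ref{lem-orbit} i), the third is bounded by $C_\eta\|\nabla h\|\cK$.

To estimate $B(\psi)$, put
\[
\omega(\delta)=\sup_\tau\int_{\{\bar E\le-e_0\}}\operatorname*{ess\,sup}_{|u|\le\delta}\big|F_E(\bar E+u,L)-F_E(\bar E,L)\big| .
\]
Then $\omega(\delta)\to0$ as $\delta\to0$. Indeed, let $\tau_n\to\tau$ and $\delta_n\to0$. The integrand is bounded, and by (F2) it tends to zero almost everywhere. Since $\chi=1$ on the support of $F_E$, Lemma \ref{lem-antonov} gives
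\[
\int B(\psi)\le\frac12Q(h^\sharp,h^\sharp)+\omega(\|\psi\|_\infty)\|\psi\|_\infty^2
\le\Big(\frac\kappa{8\pi}+C_\eta\,o(1)\Big)\|\nabla h\|^2 .
\]
Altogether, with $p=\frac1{8\pi}\|\nabla h\|^2$,
\[
\cK\ge(2-\kappa)\,p-\big(C\eta+C_\eta\,o(1)\big)(\cK+p).
\]
Recall that $2-\kappa>1$. Choosing first $\eta$ and then $d_1$ small, we get $p\le(1-c_1)\cK$.
\end{proof}

The last ingredient is the nonlinear version of the time averaging identity.

\begin{lemma}\label{lem-average}
Along a solution of (\ref{VP}) with accessible initial data, for almost every $t$,
\[
\Big|\int\dot Vg-\frac d{dt}\int\xi g\Big|\le C\big(\cK+\eps\,\cK^{1/2}\big)\qquad\text{whenever }\cK\le d_1 .
\]
\end{lemma}

\begin{proof}
Since $\xi$ and $\dot\xi$ are odd in $w$, their integrals against $\bar f$ vanish. So does that of $\cT\xi$. For each $L>0$, equation (\ref{VP}) reads $\partial_tf+\cT f-h'\partial_wf=0$. By Lemma \ref{lem-xi} we may test it with $\xi$ and integrate over $L$, which gives
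\[
\frac d{dt}\int\xi g=\eps\int\dot\xi g+\int g\,\cT\xi-\int\bar f\,h'\partial_w\xi-\int g\,h'\partial_w\xi .
\]
Using $\partial_w\bar f=F_Ew$, the identity $F_E\cT\xi=\dot{\bar f}$ and the symmetry of the Newtonian kernel,
\[
-\int\bar f\,h'\partial_w\xi=\int F_E\,\xi\,\cT h=-\int h\,\dot{\bar f}=-\int\dot{\bar U}g .
\]
We insert $\cT\xi=\chi(\dot W-\Pi\dot W)$ and $\dot W=\dot V+\dot{\bar U}$, and obtain
\[
\int\dot Vg-\frac d{dt}\int\xi g=\int\chi\,(\Pi\dot W)\,g+\int(1-\chi)\dot Wg+\int g\,h'\partial_w\xi-\eps\int\dot\xi g .
\]
The first term on the right is $O(\cK)$ by Lemma \ref{lem-rearr} iii) and Lemma \ref{lem-orbit} i). The second is $O(\cK)$ by Lemma \ref{lem-rearr} ii). Since $\partial_w\xi$ is bounded and has bounded support, the third is at most $C\|g\|\,\|\nabla h\|\le C\cK$. The last is at most $C\eps\|g\|$ by Lemma \ref{lem-xi}.
\end{proof}

We can now complete the proof of the main theorem.

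\begin{proof}[Proof of Theorem \ref{thm-main} in case (A)]
i) Define
\[
\mathcal G=\cD-\eps\int\xi g+C_1\eps^2 .
\]
We have $|\int\xi g|\le C\cK^{1/2}$. So for $C_1$ large, Proposition \ref{prop-coercive} gives
\[
c(\cK+\eps^2)\le\mathcal G\le C(\cK+\eps^2)\qquad\text{as long as }\cK\le d_1 .
\]
By Lemmas \ref{lem-law} and \ref{lem-average},
\[
\frac{d\mathcal G}{dt}\le C\eps\big(\cK+\eps\,\cK^{1/2}\big)\le C\eps\,\mathcal G .
\]
Hence, for $t\le\tau_1/\eps$ and as long as $\cK\le d_1$,
\begin{equation}\label{Kbound}
\cK_{\eps t}(f(t))\le Ce^{C\tau_1}\big(\cK_0(f(0))+\eps^2\big).
\end{equation}
We choose $d$ and $\eps_0$ so that the right side is at most $d_1/2$. Since $\cK$ is continuous in $t$, (\ref{Kbound}) then holds on all of $[0,\tau_1/\eps]$. Estimate (\ref{main}) follows from Lemma \ref{lem-rearr} ii), (\ref{L1}) and Proposition \ref{prop-coercive}. If $V$ is frozen after $\tau_1$, then $\cD$ is constant for $t\ge\tau_1/\eps$. After decreasing $d$ and $\eps_0$, Proposition \ref{prop-coercive} and continuity extend the bound to all times.

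ii) The characteristic flow preserves $dx\,dv$, $L$ and the values of $f$. Integrating over the initial positions and velocities, we get
\[
\int\big|\cF(J(t),L)-\cF(J(0),L)\big|^2=\|\bar f_{\eps t}-f(t)\|^2\le C\eps^2 .
\]
Here we set $J=\infty$ and $\cF=0$ for unbound stars. If $(J(0),L)$ lies in a fixed compact subset of $\{\cF>0\}$ and $|J(t)-J(0)|>\eta$, then the integrand is bounded below by a positive constant. Such compact sets carry all but an arbitrarily small part of the mass.
\end{proof}

\begin{remark}\label{rmk-sharp}
Let $f(0)=\bar f_0$ and suppose that $\bar\rho_{\tau_1}\ne\bar\rho_0$. Choose $\zeta\in C_c^\infty(\mathbb R^3)$ with $\int\zeta(\bar\rho_{\tau_1}-\bar\rho_0)\,dx=1$. The continuity equation and the evenness of $\bar f$ in $v$ give
\[
1+O(\eps)=\int_0^{\tau_1/\eps}\!\!\int(v\cdot\nabla\zeta)\,g\,dx\,dv\,dt\le\frac C\eps\Big(\sup_t\|g\|_{L^1}+\eps^2\Big).
\]
Thus $\sup_t\|g\|_{L^1}\ge c\eps$ for small $\eps$, and the rate in (\ref{main}) is optimal.
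\end{remark}

\subsection{The case of a central point mass}\label{sec-point}

Assume (B). All distribution functions now vanish for $L<L_0$, and we restrict all integrals to $L\ge L_0$. Let $M_1$ be an upper bound for $M+M_\bullet+\int\sigma\,dx$, and put $r_0=L_0^2/(4M_1)$. Replace the point mass by a smooth radial density of the same mass, of fixed shape, supported in $r\le r_0$ and positive at the origin. The modified problem satisfies (A), and $V$ is unchanged for $r\ge r_0$.

For both the true and the modified problem we have $|W|\le M_1/r$. Therefore
\[
E\ge\frac{L_0^2}{2r^2}-\frac{M_1}r>0\qquad\text{for }r\le r_0,\ L\ge L_0 .
\]
So the set $\{E<0,\ L\ge L_0\}$ is the same in the two problems, and so are the energy and the action on this set. The two problems have the same equilibria, which proves Theorem \ref{thm-eq}. They also have the same $F$, $\Pi$ and $\xi$.

For Theorem \ref{thm-main} we repeat Section \ref{sec-smooth}, with $W$ and $\bar E$ defined by the true potential. The boundedness of $W$ and $\dot W$ outside $\{\bar E<0\}$ was used only to estimate $\int|v|^2f$ and $\int(1-\chi)\dot Wg$. Since $1/r\le|v|/L_0$, we now have
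\[
|v|^2+|\dot W|\le C(1+\bar E_+).
\]
Both estimates then follow from Lemma \ref{lem-rearr} ii) as before. This finishes the proof of Theorem \ref{thm-main}.

\subsection{Further issues}

Some situations of physical interest are not covered. We require bounded $\cF$ with compact support, which excludes cusped halos and models of infinite extent. An unsoftened point mass is allowed only if the nearly radial orbits are empty. If such a mass grows from zero inside a King model, the frequencies of the innermost orbits change at a relative rate of order $\dot M_\bullet/M_\bullet$. This is not integrable in $\tau$, so our Gronwall argument does not apply.

Spherical symmetry is essential in the proof, since it makes $L$ an exact invariant. The equilibria $\bar f_\tau$ are in general anisotropic even when $\bar f_0$ is isotropic. We make no claim about their stability under nonspherical perturbations.

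\section{Appendix}

\begin{lemma}\label{lem-orbit}
Let $\tau\mapsto W_\tau$ be a $C^1$ family of radial $C^2$ potentials, with $Y\in C^3$ for $s>0$. Assume that on a fixed ball
\[
c\le Y''\le C,\qquad|sY'''|\le C,\qquad|\dot W|+|\Delta\dot W|\le C .
\]
Let $\phi$ be radial and $C^2$, with $|\phi|+|\Delta\phi|\le1$. For orbits inside the ball with $L>0$ the following estimates hold, with constants independent of $L$.

i) $|\partial_E\Pi\phi|\le C$.

ii) In the variables $(\tau,r,w,L)$, $\ |\Xi[\phi]|+|\partial_w\Xi[\phi]|+|\partial_\tau\Xi[\phi]|\le C$.

iii) At fixed $(J,L,\theta)$, $\ |\partial_\tau s|\le Cs$ and $|\partial_\tau N|\le C$.

\noindent Moreover, for each $L>0$ the function $\Xi[\phi]$ is Lipschitz in $(r,w)$.
\end{lemma}

\begin{proof}
Put $S=(s_++s_-)/2$ and $A=(s_+-s_-)/2$, so that $s=S-A\cos\theta$. It suffices to consider $A>0$. We regard $\phi$ and $\dot W$ as functions of $s$. From $\Delta\phi=2s\phi_{ss}+3\phi_s$ we get $|\phi_s|+|s\phi_{ss}|\le C$, and likewise for $\dot W$. In particular
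\begin{equation}\label{osc1}
|\phi-\Pi\phi|+|\partial_\theta\Xi[\phi]|+|\Xi[\phi]|\le CA\quad\text{on the orbit.}
\end{equation}
If $|u|+|su_s|\le C$, then the oscillation of $u$ on $[s_-,s_+]$ is at most $CA/s_+$. Hence
\begin{equation}\label{osc2}
\text{the oscillations of }\phi_s\text{ and }N\text{ along the orbit are at most }CA/s_+ .
\end{equation}

Let $\partial$ be a variation at fixed $L$ under which $P(s')$ changes at the rate $4s'\beta(s')$, where $\beta=\partial E-\partial W$. Write $N_\pm$ for the value of $N$ at $s_\pm$. Since $P'(s_\pm)=\mp2AN_\pm$,
\begin{equation}\label{ds}
\partial s_\pm=\pm\frac{2s_\pm\,\beta(s_\pm)}{AN_\pm}.
\end{equation}
Suppose that $|\partial s_\pm|\le\gamma s_\pm$. At fixed $\theta$, the argument of $Y''$ in (\ref{defN}) is a fixed convex combination of $s_-$ and $s_+$. The bound on $sY'''$ therefore gives
\begin{equation}\label{dN}
|\partial s|\le\gamma s,\qquad|\partial N|\le C\gamma+\|\partial Y''\|_\infty\qquad\text{at fixed }\theta .
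\end{equation}
If instead $s$ is kept fixed, then by (\ref{theta})
\begin{equation}\label{dtheta}
A\sin\theta\;\partial\theta=-\cos^2\tfrac\theta2\;\partial s_--\sin^2\tfrac\theta2\;\partial s_+ .
\end{equation}

i) For $\partial=\partial_E$ we have $\beta=1$ and $\gamma=C/A$. By (\ref{ds}) and (\ref{osc2}),
\[
|\partial_EA|\le\frac{Cs_+}A,\qquad
|\partial_ES|=\Big|\frac2{N_+}+\frac{s_-}A\Big(\frac1{N_+}-\frac1{N_-}\Big)\Big|\le C .
\]
Let $\nu=N^{-1/2}/T$, a probability density in $\theta$. By (\ref{dN}), $|\partial_E\nu|\le C/A$. Then
\[
\partial_E\Pi\phi=\int_0^{2\pi}\big(\phi(s)-\phi(S)\big)\partial_E\nu\,d\theta
+\partial_ES\int_0^{2\pi}\phi_s\,\nu\,d\theta-\partial_EA\int_0^{2\pi}\phi_s\,\nu\cos\theta\,d\theta .
\]
The first two terms are bounded. The last integral is $O(A/s_+)$ by (\ref{osc2}), so the third term is bounded too.

ii) At fixed $r$ we have $\partial_wE=w$, and
\[
\partial_w\Xi=w\,\partial_E\Xi\big|_\theta+\partial_w\theta\;\partial_\theta\Xi .
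\]
By (\ref{Xi}), (\ref{osc1}) and (\ref{dN}), $|\partial_E\Xi|_\theta|\le Cs_+/A$. Since $rw=A\sqrt N\sin\theta$ and $r^2\ge2s_+\sin^2\frac\theta2$, we have $|w|\le CA/\sqrt{s_+}$. The right side of (\ref{dtheta}) is at most $C|w|s/A\le C\sqrt s\,|\sin\theta|$. Thus $|\partial_w\theta|\le C\sqrt s/A$. With (\ref{osc1}) we conclude that $|\partial_w\Xi|\le C\sqrt{s_+}$.

For $\partial=\partial_\tau$ at fixed $(r,w,L)$ we have $\beta(s')=\dot W(s)-\dot W(s')$. Hence
\[
|\beta(s_-)|\le CA\sin^2\tfrac\theta2,\qquad|\beta(s_+)|\le CA\cos^2\tfrac\theta2 .
\]
So $\gamma=C$, and $|\partial_\tau\Xi|_\theta|\le C$ by (\ref{dN}). The right side of (\ref{dtheta}) is at most $Cs_+\sin^2\theta$. Thus $|\partial_\tau\theta|\le Cs_+/A$, and $|\partial_\tau\Xi|\le C$ by (\ref{osc1}).

iii) By (\ref{varJ}), at fixed $(J,L)$ we have $\beta(s')=\Pi\dot W-\dot W(s')=O(A)$. So $\gamma=C$, and (\ref{dN}) gives the claim.

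Finally fix $L>0$, and allow the constants to depend on $L$. Then $s_-\ge c$. The derivative $\partial_rE=W'-L^2/r^3$ vanishes somewhere on the orbit, so it is $O(A)$. By (\ref{ds}), the $r$-derivatives of $s_\pm$ and $N$ are bounded. From $A\cos\theta=S-s$ and $A\sin\theta=rw/\sqrt N$ we get $|\partial_r\theta|\le C/A$. Thus $\partial_r\Xi$ is bounded. By (\ref{osc1}), $\Xi$ is continuous at the circular orbit, and so it is Lipschitz.
\end{proof}

\end{document}
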